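\documentclass[10pt,twoside,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Sone}{\mathbb{S}^{1}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\Ha}{\mathcal{H}}
\newcommand{\cur}[1]{[\![#1]\!]}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator{\diam}{diam}

\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}{Definition}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{remark}{Remark}[section]

\begin{document}
\title[Failure of density bounds]{Failure of Density Bounds\\ for Elliptic Parametric Functionals\\ in Higher Codimension}
\author{Claude}
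\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct integral currents that minimize a smooth, uniformly convex, translation invariant parametric integral and have infinite density at an interior point. Hence there is no monotonicity formula for general anisotropic minimizers. The method also gives conformal solutions of the anisotropic Plateau problem with arbitrarily small H\"older exponent, and smooth stationary submanifolds that violate the Michael--Simon inequality.
\end{abstract}

\maketitle

\section{\bf Introduction}
\noindent
This paper is concerned with the parametric integrals
\begin{equation*}
\F(T):=\int \Psi(\vec T)\,d\|T\| ,
\end{equation*}
where $T$ is a compactly supported $m$-dimensional integral current in $\R^{n}$, $2\le m<n$, with orientation $\vec T$ and mass measure $\|T\|$, and $\Psi$ is a norm on the space $\Lambda_{m}\R^{n}$ of $m$-vectors. The Euclidean norm gives the area. Our integrands will belong to the following class.

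\begin{defn}[Elliptic norm]
A norm $\Psi$ is elliptic if it is of class $C^{\infty}$ away from the origin and $D^{2}(\Psi^{2})$ is positive definite there. Equivalently, its unit sphere is smooth and has positive principal curvatures.
\end{defn}

\noindent
For such a norm $\Psi-k|\cdot|$ is convex for some $k>0$. So $\F$ is elliptic in the sense of Almgren and Federer (see \cite{Alm} and \cite[5.1.2]{Fed}), which is the parametric form of uniform strict quasiconvexity.

\begin{defn}[Minimizers and stationary surfaces]
An integral current $T$ is a minimizer of $\F$ if $\F(T)\le \F(T')$ for every integral current $T'$ with $\partial T'=\partial T$. A submanifold, or a varifold, is stationary if the first variation of $\F$ vanishes along every smooth compactly supported vector field.
\end{defn}

\noindent
For the area, the ratio $r^{-m}\|T\|(\B_{r}(y))$ is nondecreasing as long as the ball does not meet the boundary. This monotonicity formula bounds the ratio from above and from below, and the analysis of singularities starts from these two bounds. It is an old problem to find a substitute for other elliptic integrands. Allard \cite{All74} showed that a formula of the classical type characterizes the area up to a linear change of variables. His result does not exclude other monotone quantities, nor the density bounds themselves.

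\noindent
For minimizers the lower bound follows from the isoperimetric inequality \cite[5.1.6]{Fed}. The upper bound follows by direct comparison in codimension one, and for minimizing sets or chains modulo two. For integral currents of higher codimension the comparison surfaces carry uncontrolled multiplicities, and the general estimate available comes from comparison with cones. If $c_{0}|\xi|\le\Psi(\xi)\le c_{1}|\xi|$, it says that
\begin{equation}\label{weak}
r\mapsto r^{-mc_{0}/c_{1}}\,\|T\|(\B_{r}(y))\quad\mbox{is nondecreasing}.
\end{equation}
We refer to the recent lectures of De Rosa \cite{DR} for this estimate and for the state of the problem. To our knowledge it has remained open whether the density of a minimizer is finite.
\smallskip

\noindent
We show that it need not be. For each $m\ge2$ there is $n_{0}(m)$ with the following property. Given $n\ge n_{0}(m)$ and \emph{any} $\alpha\in(0,m)$, there are an elliptic norm on $\Lambda_{m}\R^{n}$ and a minimizer $T$ such that
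\begin{equation}\label{goal}
c\,r^{\alpha}\le \|T\|(\B_{r}(0))\le C\,r^{\alpha}\qquad\mbox{for } 0<r\le1
\end{equation}
(Theorem \ref{main}). The origin is an interior point, the boundary of $T$ is a smooth sphere, and away from the origin $T$ is a smooth embedded submanifold of multiplicity one. Thus no monotone quantity controls the mass ratio, and the exponent in \eqref{weak} cannot be replaced by any positive number independent of $\Psi$.

\noindent
The method settles two related questions. Hildebrandt and von der Mosel \cite{HM1,HM2} proved that conformally parametrized minimizing discs in $\R^{n}$ are H\"older continuous, and that they are locally of class $W^{2,2}\cap C^{1,\sigma}$ when the integrand has a so-called perfect dominance function. We show that ellipticity alone does not give this higher regularity, nor any fixed H\"older exponent (Corollary \ref{cartan}). Secondly, the lower density bound fails for stationary surfaces. We find an elliptic norm with a smooth, properly embedded, stationary $m$-dimensional submanifold of linear volume growth, so that the inequality of Michael and Simon \cite{MiS} does not extend to all elliptic integrands (Theorem \ref{tube} and Corollary \ref{ms}).

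\noindent
In all these examples the codimension is large. We make no claim about small codimension, about integrands close to the area, or about those satisfying the atomic condition of \cite{DDG}.
\smallskip

\noindent
Several singular minimizers were known before. Morgan \cite{Mor} showed that the cone over the Clifford torus minimizes an elliptic integral in $\R^{4}$. Guerra and Tione \cite{GT} recently found a singular Lipschitz minimizer of a smooth strongly polyconvex functional in two dimensions. Cones and Lipschitz graphs have bounded mass ratios, so these examples do not bear on \eqref{goal}. From \v{S}ver\'ak and Yan \cite{SY} and Mooney and Savin \cite{MoS} we take the plan of choosing the map first and fitting the integrand to it afterwards.

\noindent
To fit the integrand we use an argument resembling one of Isernia, Leone and Verde \cite[Theorem 4.1 and Lemma 7.1]{ILV}, which has its roots in \cite{AF} and \cite{CPSV}. A strict convexity inequality that holds only at certain points persists at nearby points. It can then be made global by subtracting a small multiple of a reference integrand, passing to the envelope, and adding the reference integrand back. In \cite{ILV} the points in question are the large gradients. Here they are the tangent planes of the intended minimizer. We need the resulting norm to lie above a constant form on all simple vectors, because this form will be a calibration in the sense of \cite{HL}. Section \ref{char} gives necessary and sufficient conditions for this.

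\noindent
The minimizer is part of a leaf of a foliation of Hirsch type \cite{Hir}, built on Smale's solenoid \cite{Sma}. At distance $\rho^{j}$ from the origin it has $2^{j}$ sheets of size $\rho^{j}$. Although the number of sheets is unbounded, all their tangent planes lie in one compact manifold. The only restriction on $\rho$ is $2\rho^{m}<1$, which is also the condition for finite mass.

\section{\bf Notation and hypotheses}\label{defi}
\noindent
Throughout, $m\ge2$. We write $\B_{r}(y)$ for an open ball, and $\B_{r}$ if $y=0$. The values of the positive constants $c,C$ may vary. We put $W=\Lambda_{m}\R^{n}$ and identify $W^{*}$ with the constant $m$-forms. A nonzero simple vector $v_{1}\wedge\dots\wedge v_{m}$ determines the plane spanned by $v_{1},\dots,v_{m}$, which we call its plane.

\subsection{The solenoid}
Regard $\Sone\subset\mathbb{C}$ as a subset of $\R^{m}=\mathbb{C}\times\R^{m-2}$, and define
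\begin{equation*}
h(\theta,x)=\Bigl(\theta^{2},\ \frac{\theta}{2}+\frac{x}{4}\Bigr),\qquad (\theta,x)\in\Sone\times\B_{3/2}\subset\Sone\times\R^{m}.
\end{equation*}
The fibres over $\theta$ and $-\theta$ are sent to two disjoint balls in the fibre over $\theta^{2}$. Hence $h$ is a diffeomorphism onto an open subset of $\Sone\times\B_{7/8}$. Set
\begin{equation*}
S=\Sone\times\overline{\B}_{1},\qquad \Sigma=\bigcap_{j\ge0}h^{j}(S),\qquad X=(\Sone\times\B_{3/2})\setminus\Sigma,\qquad P=S\setminus\inte h(S).
\end{equation*}
Then $h(X)\subset X$ and $S\setminus\Sigma=\bigcup_{j\ge0}h^{j}(P)$. The fibre $P_{\theta}$ of $P$ is $\overline{\B}_{1}$ with the two balls $\B_{1/4}(\pm\sqrt{\theta}/2)$ removed. Its interior is connected, since $m\ge2$.

\noindent
Let $\N$ be the quotient of $X$ by the identifications $p\sim h(p)$. It is the compact manifold without boundary obtained from $P$ by gluing $\partial S$ to $h(\partial S)$ through $h$, and the projection $X\to\N$ is a local diffeomorphism. An open set $U\subset X$ which projects injectively will be identified with its image. Writing $\theta=e^{it}$, we obtain local coordinates $(t,x)$ on $\N$. We fix a Riemannian distance on $\N$.

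\subsection{Homogeneous functions and forms}
Fix a number $\rho>0$ with
\begin{equation}\label{rho}
2\rho^{m}<1 .
\end{equation}
By a form on $X$ we mean a differential form in the variables $x$ whose coefficients are smooth in $(\theta,x)$. \emph{The differential $d$ acts on $x$ only.} Since $h$ maps fibres into fibres, the pull-back $h^{*}$ is defined on these forms and commutes with $d$.

\begin{defn}
A function $f\in C^{\infty}(X)$ is homogeneous if $f\circ h=\rho f$. A form $\lambda$ of degree $m-1$ or $m$ is homogeneous if $h^{*}\lambda=\rho^{m}\lambda$.
\end{defn}

\noindent
We call $df_{1}\wedge\dots\wedge df_{m}$ the Jacobian with factors $f_{1},\dots,f_{m}$. It is homogeneous if its factors are. Homogeneity is preserved under multiplication by functions on $\N$. Supports and zero sets of homogeneous objects will be viewed as subsets of $\N$.

\noindent
If $U\subset X$ projects injectively, every $f\in C_{c}^{\infty}(U)$ has a unique homogeneous extension supported in $U\subset\N$. It is the locally finite sum $\sum_{j\in\Z}\rho^{j}f\circ h^{-j}$, where each term is taken to be zero where it is undefined. Forms are extended in the same way, with the weights $\rho^{mj}$.

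\subsection{\bf Hypotheses}
In Section \ref{char} we consider a set $\Gamma\subset W$, a map $\ell:\Gamma\to W^{*}$, $\tau\mapsto\ell_{\tau}$, and a closed, possibly empty, set $Z\subset W$. The relevant conditions are:
\begin{itemize}
\item[$(\Ha1)$] $\Gamma=-\Gamma$ is a nonempty compact smooth submanifold without boundary, and $\ell$ is smooth and odd;
\smallskip
\item[$(\Ha2)$] there is $k>0$ such that $\ell_{\tau}(\tau)=1$ and $\ell_{\tau}(\tau')\le1-k|\tau-\tau'|^{2}$ for all $\tau,\tau'\in\Gamma$;
\smallskip
\item[$(\Ha3)$] $Z\cap\conv\Gamma\subset\Gamma$;
\smallskip
\item[$(\Ha4)$] there is $L>0$ such that $\ell_{\tau}(\xi)\ge1-L|\xi-\tau|^{2}$ for all $\tau\in\Gamma$ and $\xi\in Z$.
\end{itemize}

\section{\bf Technical Lemmas}
\noindent
We begin with two facts of linear algebra.

\begin{lem}\label{linear}
Let $\xi\in W$ be a nonzero simple vector with plane $\Pi$, and let $f_{1},\dots,f_{m},g$ be covectors.
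\begin{itemize}
\item[(i)] Suppose that $(f_{1}\wedge\dots\wedge f_{m})(\xi)\ne0$, and that this number becomes zero when any one of the $f_{a}$ is replaced by $g$. Then $g$ vanishes on $\Pi$.
\item[(ii)] If $f_{1}$ and $f_{2}$ vanish on the plane of a nonzero simple vector $\tau$, then
\begin{equation*}
|(f_{1}\wedge\dots\wedge f_{m})(\xi)|\le|f_{1}|\cdots|f_{m}|\,\frac{|\xi-\tau|^{2}}{|\xi|}.
\end{equation*}
\end{itemize}
\end{lem}

\begin{proof}
In (i) the restrictions $f_{a}|_{\Pi}$ form a basis of $\Pi^{*}$, and the coordinates of $g|_{\Pi}$ in this basis vanish by Cramer's rule. In (ii), Hadamard's inequality bounds the left-hand side by $|\xi|\prod_{a}\|f_{a}|_{\Pi}\|$. For $a=1,2$, denoting the contraction by $\iota$, we have
$|\xi|\,\|f_{a}|_{\Pi}\|=|\iota_{f_{a}}\xi|=|\iota_{f_{a}}(\xi-\tau)|\le|f_{a}|\,|\xi-\tau|$.
\end{proof}

\noindent
The next lemma writes certain forms as sums of Jacobians. We put $dx=dx_{1}\wedge\dots\wedge dx_{m}$.

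\begin{lem}\label{jac}
The following statements hold on $\R\times\R^{m}$, and also on $\R^{m}$ if the parameter $t$ is omitted.
\begin{itemize}
\item[(i)] If the $(m-1)$-form $\lambda$ has compact support in an open set $O$, then $d\lambda$ is a sum of $m$ Jacobians with factors in $C_{c}^{\infty}(O)$.
\item[(ii)] For every point $p$, the form $|p'-p|^{2}dx$, in the variable $p'=(t,x)$, is a finite sum of Jacobians of the following kind: two factors are homogeneous quadratic polynomials in $p'-p$, with coefficients independent of $p$, and the others are among $x_{1},\dots,x_{m}$.
\end{itemize}
\end{lem}

\begin{proof}
(i) Write $\lambda=\sum_{a}f_{a}\bigwedge_{b\ne a}dx_{b}$, and take $\zeta\in C_{c}^{\infty}(O)$ equal to $1$ near $\spt\lambda$. Then $d\lambda=\sum_{a}df_{a}\wedge\bigwedge_{b\ne a}d(\zeta x_{b})$.

\noindent
(ii) Let $p'-p=(s,u)$. Replacing $dx_{1},dx_{2}$ in $dx$ by $d(su_{1}),d(su_{2})$ gives $s^{2}dx$. For each $a$ choose $b\ne a$. Replacing $dx_{a},dx_{b}$ by $d(u_{a}^{2}/2),d(u_{a}u_{b})$ gives $u_{a}^{2}\,dx$. Now add these forms.
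\end{proof}

\noindent
We recall the Poincar\'e lemmas (see \cite[Chapter I]{BT}). The usual primitives are obtained by fixed partitions of unity and integrations, so they depend smoothly on parameters.

\begin{lem}\label{poinc}
{\rm(i)} A smooth family of closed forms of positive degree on an open cube has a smooth family of primitives.

\noindent
{\rm(ii)} Let $\Omega\subset\R^{m}$ be open and connected. A smooth family of $m$-forms with zero integral, supported in a fixed compact subset of $\Omega$, has a smooth family of primitives supported in a fixed compact subset of $\Omega$.
\end{lem}

\noindent
Condition \eqref{rho} enters the construction of the integrand through the following result.

\begin{lem}\label{exact}
Every homogeneous $m$-form $\mu$ on $X$ is the differential of a homogeneous $(m-1)$-form.
\end{lem}

\begin{proof}
The collar $A=\Sone\times\{7/8<|x|<9/8\}$ projects injectively to $\N$. Integrating in the radial direction from $|x|=1$, we find a form $\lambda_{0}$ on $A$ with $d\lambda_{0}=\mu$ which vanishes on $\{|x|=1\}$. Let $\nu$ be a closed $(m-1)$-form on $\R^{m}\setminus\{0\}$ with $\int_{\partial\B_{1}}\nu=1$, and let $\zeta\in C_{c}^{\infty}(A)$ be equal to $1$ near $\partial S$. For a function $v\in C^{\infty}(\Sone)$ to be determined, let $\lambda_{1}$ be the homogeneous extension of $\zeta(\lambda_{0}+v(\theta)\nu)$.

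\noindent
The form $\mu-d\lambda_{1}$ vanishes near $\partial S$, and by homogeneity near $h(\partial S)$. The holes of $P_{\theta}$ are the images under $h$ of the unit balls over the two square roots of $\theta$. Therefore Stokes' theorem gives
\begin{equation}\label{flux}
\int_{P_{\theta}}(\mu-d\lambda_{1})=v_{0}(\theta)-v(\theta)+\rho^{m}\mathcal{L}v(\theta),
\end{equation}
where
\begin{equation*}
v_{0}(\theta)=\int_{P_{\theta}}\mu,\qquad \mathcal{L}v(e^{it})=v(e^{it/2})+v(-e^{it/2}).
\end{equation*}
The function $v_{0}$ is smooth, and $\mathcal{L}$ has norm at most $2$ on each space $C^{l}(\Sone)$. By \eqref{rho}, the series $v=\sum_{j\ge0}(\rho^{m}\mathcal{L})^{j}v_{0}$ defines a smooth function. For this $v$ the integral \eqref{flux} vanishes for every $\theta$.

\noindent
So the restriction of $\mu-d\lambda_{1}$ to $\inte P$ has compact support and zero integral on each fibre. Over an arc of $\Sone$, rotations of the $(x_{1},x_{2})$-plane identify these fibres with a fixed connected open set. Lemma \ref{poinc}(ii) and a partition of unity in $\theta$, which commutes with $d$, give a primitive compactly supported in $\inte P$. Let $\lambda_{2}$ be its homogeneous extension. Then $\mu=d(\lambda_{1}+\lambda_{2})$ on $P$, and hence on $X$.
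\end{proof}

\section{\bf Characterization of the jets of elliptic norms}\label{char}
\noindent
We now determine when an elliptic norm can be prescribed to first order on $\Gamma$ and bounded below on $Z$. For $Z=\emptyset$ the statement is a symmetric version of a theorem of Ghomi \cite{Gho}. An envelope argument similar to that of \cite{ILV} lets us take $Z$ into account.

\begin{thm}\label{ext}
Assume $(\Ha1)$, and let $Z\subset W$ be closed. Conditions $(\Ha2)$--$(\Ha4)$ hold if and only if there is an elliptic norm $\Psi$ such that
\begin{equation}\label{jet}
\Psi(\tau)=1\ \mbox{ and }\ D\Psi(\tau)=\ell_{\tau}\quad\mbox{for }\tau\in\Gamma,\qquad\quad \Psi\ge1\ \mbox{ on } Z.
\end{equation}
\end{thm}

\begin{proof}
Suppose that $\Psi$ exists. Then $\ell_{\tau}(\tau)=1$ by Euler's identity. The Hessian of $\Psi^{2}$ is $0$-homogeneous and positive definite, so
\begin{equation*}
k|\xi-\tau|^{2}\le\tfrac12\Psi(\xi)^{2}-\tfrac12-\ell_{\tau}(\xi-\tau)\le L|\xi-\tau|^{2}\qquad(\tau\in\Gamma,\ \xi\in W)
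\end{equation*}
for some $k,L>0$. This gives $(\Ha2)$ and $(\Ha4)$. By strict convexity $\Psi<1$ on $(\conv\Gamma)\setminus\Gamma$, which gives $(\Ha3)$.

\noindent
We prove the converse in four steps.
\medskip

\noindent
{\it Step 1: strict convexity at the points of $\Gamma$.}
Let $\delta(\xi)=\dist(\xi,\Gamma)$, and let $\pi$ be the nearest point projection onto $\Gamma$. Both $\delta^{2}$ and $\pi$ are smooth near $\Gamma$. Choose an even function $b\in C_{c}^{\infty}(W)$ such that
\begin{equation}\label{b}
b(\xi)=\ell_{\pi(\xi)}(\xi)=1+\ell_{\pi(\xi)}(\xi-\pi(\xi))\qquad\mbox{near }\Gamma .
\end{equation}
By $(\Ha2)$, $\ell_{\tau}$ vanishes on the tangent space of $\Gamma$ at $\tau$. Hence $b(\tau)=1$ and $Db(\tau)=\ell_{\tau}$ on $\Gamma$. The same is true of
\begin{equation*}
g_{K}=b+K\delta^{2},\qquad K>0.
\end{equation*}
Let $\tau\in\Gamma$ and $\xi\in W$, and let $\tau'\in\Gamma$ be a point nearest to $\xi$. Expanding $b$ at $\tau'$, and using $(\Ha2)$ and the Lipschitz continuity of $\ell$, we get
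\begin{align*}
g_{K}(\xi)-\ell_{\tau}(\xi)&\ge1-\ell_{\tau}(\tau')+(\ell_{\tau'}-\ell_{\tau})(\xi-\tau')+(K-C)\delta(\xi)^{2}\\
&\ge k|\tau-\tau'|^{2}-C|\tau-\tau'|\,\delta(\xi)+(K-C)\delta(\xi)^{2},
\end{align*}
with $C$ independent of $K$. There is $K_{0}\ge L$ such that for $K\ge K_{0}$ the last line is at least $\frac{k}{2}(|\tau-\tau'|^{2}+\delta(\xi)^{2})$. With $\kappa=k/16$, it follows that
\begin{equation}\label{atGamma}
g_{K}(\xi)\ge g_{K}(\tau)+Dg_{K}(\tau)(\xi-\tau)+4\kappa|\xi-\tau|^{2}\qquad(\tau\in\Gamma,\ \xi\in W).
\end{equation}

\medskip
\noindent
{\it Step 2: strict convexity at nearby points.}
Fix $K\ge K_{0}$. We claim that there is a symmetric open neighbourhood $U_{K}$ of $\Gamma$, on which $g_{K}$ is smooth and \eqref{b} holds, such that
\begin{equation}\label{near}
g_{K}(\xi)\ge g_{K}(\eta)+Dg_{K}(\eta)(\xi-\eta)+\kappa|\xi-\eta|^{2}\qquad(\eta\in U_{K},\ \xi\in W).
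\end{equation}
By \eqref{atGamma}, $D^{2}g_{K}\ge8\kappa$ on $\Gamma$. Choose $r>0$ such that, on $\{\delta\le2r\}$, formula \eqref{b} holds, $g_{K}$ is smooth, and $D^{2}g_{K}\ge2\kappa$. Let $\delta(\eta)<r/4$. If $|\xi-\eta|\le r$, then \eqref{near} follows from Taylor's formula.

\noindent
If $|\xi-\eta|>r$, put $\tau=\pi(\eta)$, so that $|\xi-\tau|\ge\frac34|\xi-\eta|$. The affine functions tangent to $g_{K}$ at $\tau$ and at $\eta$ differ at $\xi$ by at most $C\delta(\eta)|\xi-\eta|$, where $C$ may now depend on $K$. Thus \eqref{atGamma} gives
\begin{equation*}
g_{K}(\xi)-g_{K}(\eta)-Dg_{K}(\eta)(\xi-\eta)\ge2\kappa|\xi-\eta|^{2}-C\delta(\eta)|\xi-\eta| .
\end{equation*}
This implies \eqref{near} as soon as $C\delta(\eta)<\kappa r$, and the claim is proved.

\medskip
\noindent
{\it Step 3: the envelope.}
Denoting by $(\cdot)^{**}$ the largest convex minorant, set
\begin{equation*}
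G_{K}=(g_{K}-\kappa|\cdot|^{2})^{**}+\kappa|\cdot|^{2}.
\end{equation*}
By \eqref{near}, $g_{K}-\kappa|\cdot|^{2}$ has a global supporting affine function at every point of $U_{K}$. So $G_{K}$ is finite, even and bounded below, and $G_{K}=g_{K}$ on $U_{K}$. The function $\dist(\cdot,\conv\Gamma)^{2}$ is convex and does not exceed $\delta^{2}$. By maximality of the envelope,
\begin{equation}\label{raise}
G_{K}\ge G_{K_{0}}+(K-K_{0})\dist(\cdot,\conv\Gamma)^{2}.
\end{equation}
On $Z\cap U_{K_{0}}$, \eqref{b} and $(\Ha4)$ give $G_{K_{0}}=g_{K_{0}}\ge1+(K_{0}-L)\delta^{2}\ge1$. By $(\Ha3)$, the closed set $Z\setminus U_{K_{0}}$ is disjoint from the compact set $\conv\Gamma$, so it has positive distance from it. In view of \eqref{raise} we can fix $K$ so large that $G:=G_{K}$ satisfies $G\ge1$ on all of $Z$.

\medskip
\noindent
{\it Step 4: smoothing.}
Let $G^{\varepsilon}$ be the convolution of $G$ with a nonnegative even mollifier of radius $\varepsilon$. Then $D^{2}G^{\varepsilon}\ge2\kappa$, and $G^{\varepsilon}\ge G$ by Jensen's inequality. Take an even $\chi\in C_{c}^{\infty}(U_{K})$ with $0\le\chi\le1$ and $\chi=1$ near $\Gamma$, and put
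\begin{equation*}
\widetilde G=G^{\varepsilon}+\chi\,(G-G^{\varepsilon}).
\end{equation*}
Since $G$ is smooth on $U_{K}$, the second term is smooth and tends to zero in $C^{2}$. For small $\varepsilon$ the function $\widetilde G$ is therefore smooth and even, with $D^{2}\widetilde G\ge\kappa$. Moreover $\widetilde G\ge G$ everywhere and $\widetilde G=g_{K}$ near $\Gamma$.

\noindent
The only minimum point of $\widetilde G$ is $0\notin\Gamma$, so $\widetilde G(0)<1$. Hence $\{\widetilde G\le1\}$ is a symmetric convex body whose boundary is smooth and has positive principal curvatures. It is the unit ball of an elliptic norm $\Psi$, and $\Psi=1$ on $\Gamma$, $\Psi\ge1$ on $Z$. For $\tau\in\Gamma$, the covector $D\Psi(\tau)$ is a multiple of $D\widetilde G(\tau)=\ell_{\tau}$. Both take the value $1$ at $\tau$, so they coincide.
\end{proof}

\section{\bf Calibrated homogeneous maps}\label{calib}
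\noindent
In this section we map $X$ into $\R^{n}$ so that Theorem \ref{ext} applies to the tangent planes of the fibres.

\noindent
Cover $\N$ by open coordinate cubes $Q_{1},\dots,Q_{I}$, in the variables $(t,x)$, so small that each concentric cube $5Q_{i}$ is still contained in a chart. Fix a partition of unity $\psi_{i}\in C_{c}^{\infty}(Q_{i})$ on $\N$. These choices depend only on $m$. We form a list of homogeneous functions in three groups.
\smallskip

\noindent
(a) Let $\mu_{0}$ be the sum of the homogeneous extensions of the forms $\psi_{i}\,dx$. Then $\mu_{0}=a_{0}\,dx$ with $a_{0}>0$. By Lemma \ref{exact}, $\mu_{0}=d\lambda=\sum_{i}d(\psi_{i}\lambda)$ with $\lambda$ homogeneous. By Lemma \ref{jac}(i), $\mu_{0}$ is a sum of $mI$ Jacobians of homogeneous functions, \emph{each having all its factors supported in a single cube $Q_{i}$}. We put these factors in the list.
\smallskip

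\noindent
(b) For $1\le i\le I$, let $\mu_{i}$ be the product of $\mu_{0}$ and a smooth nonnegative function on $\N$ whose zero set is $\overline{3Q_{i}}$. By Lemma \ref{exact} it has a homogeneous primitive $\lambda$. This primitive is closed on $3Q_{i}$, so $\lambda=d\lambda'$ there by Lemma \ref{poinc}(i). Take $\zeta\in C_{c}^{\infty}(3Q_{i})$ equal to $1$ on $2Q_{i}$. After subtracting the homogeneous extension of $d(\zeta\lambda')$, we may assume that $\lambda=0$ on $2Q_{i}$. Now apply Lemma \ref{jac}(i) to each $\psi_{j}\lambda$, with $O=Q_{j}\setminus\overline{Q_{i}}$. This writes $\mu_{i}$ as a sum of $mI$ Jacobians of homogeneous functions, \emph{all of whose factors vanish on $Q_{i}$}. We add these factors to the list.
\smallskip

\noindent
(c) For $1\le i\le I$, fix $\chi_{i}\in C_{c}^{\infty}(5Q_{i})$ equal to $1$ on $4Q_{i}$. We add the homogeneous extensions of the functions $\chi_{i}q$, where $q$ runs over the monomials in $(t,x)$ of degree $0$, $1$ and $2$.
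\smallskip

\noindent
The length of the list,
\begin{equation*}
n_{0}(m)=m^{2}I(I+1)+I\binom{m+3}{2},
\end{equation*}
does not depend on $\rho$. From now on $F:X\to\R^{n}$, $n\ge n_{0}(m)$, is any map with homogeneous components, the first $n_{0}(m)$ of which are the listed functions.

\begin{lem}\label{inj}
The map $F$ is injective, and $c\rho^{j}\le|F|\le C\rho^{j}$ on $h^{j}(P)$ for all $j\ge0$.
\end{lem}

\begin{proof}
The extension of $\chi_{i}$ does not vanish over $Q_{i}$. So $F$ has no zeros, and the bounds follow from the compactness of $P$ and homogeneity.

\noindent
Suppose that $F(p)=F(p')$, with $p$ lying over $Q_{i}$. The extension of $\chi_{i}$ is nonzero at $p'$, so $p'$ lies over $5Q_{i}$. Dividing the extensions of $\chi_{i}t$ and $\chi_{i}x_{a}$ by that of $\chi_{i}$, we see that $p$ and $p'$ have the same image in $\N$. Thus, up to exchanging them, $p'=h^{j}(p)$ for some $j\ge0$. Then $F(p)=\rho^{j}F(p)$, whence $j=0$.
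\end{proof}

\noindent
The normalized Gauss map
\begin{equation*}
\tau=\frac{\partial_{x_{1}}F\wedge\dots\wedge\partial_{x_{m}}F}{a_{0}}
\end{equation*}
is invariant under $h$, so it defines a smooth map $\tau:\N\to W$. If $f$ is a listed function, let $f^{\sharp}$ be the corresponding coordinate covector of $\R^{n}$. By linearity, $(\chi_{i}q)^{\sharp}$ is defined for every polynomial $q$ of degree at most two. For all these functions
\begin{equation}\label{pair}
(f_{1}^{\sharp}\wedge\dots\wedge f_{m}^{\sharp})(\tau(p))=\frac{df_{1}\wedge\dots\wedge df_{m}}{\mu_{0}}(p).
\end{equation}
For $0\le i\le I$, let $\omega_{i}\in W^{*}$ be obtained from the chosen decomposition of $\mu_{i}$ by replacing each $df$ with $f^{\sharp}$. Then $\omega_{i}(\tau)=\mu_{i}/\mu_{0}$. We put
\begin{equation*}
\omega=\omega_{0},\qquad Z=\{\xi\in W:\ \xi\mbox{ is simple and }\omega(\xi)=1\}.
\end{equation*}
The set $Z$ is closed and contains $\tau(\N)$. In particular $F$ is an immersion on each fibre.

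\noindent
For $p\in\overline{3Q_{i}}$, let $\gamma_{i,p}\in W^{*}$ be obtained from the sum in Lemma \ref{jac}(ii) by replacing each $dq$ with $(\chi_{i}q)^{\sharp}$. It depends smoothly on $p$, and in the coordinates of $5Q_{i}$
\begin{equation}\label{gamma}
\gamma_{i,p}(\tau(p'))=\frac{|p'-p|^{2}}{a_{0}(p')}\qquad\mbox{for }p'\in4Q_{i}.
\end{equation}

\begin{lem}\label{beta}
There is a smooth map $\N\ni p\mapsto\beta_{p}\in W^{*}$ such that
\begin{equation}\label{betaest}
\beta_{p}(\tau(p'))\ge c\dist(p,p')^{2},\qquad|\beta_{p}(\xi)|\le C|\xi-\tau(p)|^{2}
\end{equation}
for all $p,p'\in\N$ and $\xi\in Z$. Moreover $\tau:\N\to W$ is an embedding.
\end{lem}

\begin{proof}
For $p\in Q_{i}$ let $\beta_{i,p}=\gamma_{i,p}+K\omega_{i}$, with $K$ large. On $4Q_{i}$ we have \eqref{gamma} and $\omega_{i}(\tau)\ge0$. On the compact set $\N\setminus4Q_{i}$ the function $\omega_{i}(\tau)$ has a positive minimum, while $\gamma_{i,p}(\tau)$ is bounded uniformly in $p$. Hence for large $K$ the first inequality in \eqref{betaest} holds for $\beta_{i,p}$, uniformly in $p\in Q_{i}$.

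\noindent
Each wedge product in $\beta_{i,p}$ has two factors that vanish on the plane of $\tau(p)$. For $\gamma_{i,p}$ these come from the two quadratic polynomials centred at $p$. For $\omega_{i}$ all the factors have this property, by (b). Since $|\xi|\ge1/|\omega|$ on $Z$, Lemma \ref{linear}(ii) gives the second inequality for $\beta_{i,p}$. Both inequalities pass to $\beta_{p}=\sum_{i}\psi_{i}(p)\beta_{i,p}$.

\noindent
Taking $\xi=\tau(p')$ we obtain $\dist(p,p')\le C|\tau(p)-\tau(p')|$. So $\tau$ is an injective immersion of a compact manifold.
\end{proof}

\begin{lem}\label{hull}
Every simple vector in $\conv\tau(\N)$ belongs to $\tau(\N)$.
\end{lem}

\begin{proof}
Let $\xi=\sum_{l}c_{l}\,\tau(p_{l})$ be simple, where the sum is finite, $c_{l}>0$ and $\sum_{l}c_{l}=1$. Then $\omega(\xi)=1$. Let $\Pi$ be the plane of $\xi$.

\noindent
We first show that the points $p_{l}$ lie in a single chart. One of the terms $f_{1}^{\sharp}\wedge\dots\wedge f_{m}^{\sharp}$ of $\omega$ is nonzero on $\xi$. By (a), the functions $f_{1},\dots,f_{m}$ are supported in one cube $Q_{i}$. Let $g$ be a listed function which vanishes on $Q_{i}$. If one factor of $df_{1}\wedge\dots\wedge df_{m}$ is replaced by $g$, the resulting Jacobian is identically zero: $dg$ vanishes on $Q_{i}$, and the other $m-1\ge1$ differentials vanish outside $Q_{i}$. By \eqref{pair} and Lemma \ref{linear}(i), $g^{\sharp}$ vanishes on $\Pi$. By (b) this applies to all the factors of $\omega_{i}$, so
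\begin{equation*}
0=\omega_{i}(\xi)=\sum_{l}c_{l}\,\frac{\mu_{i}}{\mu_{0}}(p_{l}).
\end{equation*}
Therefore every $p_{l}$ lies in $\overline{3Q_{i}}$.

\noindent
We now work in the coordinates of $5Q_{i}$. Put $c_{l}'=c_{l}/a_{0}(p_{l})$, and let $p\in\overline{3Q_{i}}$ be the barycentre of the points $p_{l}$ with the weights $c_{l}'$. By \eqref{pair},
\begin{equation*}
\bigl((\chi_{i}x_{1})^{\sharp}\wedge\dots\wedge(\chi_{i}x_{m})^{\sharp}\bigr)(\xi)=\sum_{l}c_{l}'>0 .
\end{equation*}
Let $q$ be a homogeneous quadratic polynomial in $p'-p$. If the $a$-th factor above is replaced by $(\chi_{i}q)^{\sharp}$, the value becomes $\sum_{l}c_{l}'\,\partial_{x_{a}}q(p_{l})$. This is zero, because $\partial_{x_{a}}q$ is linear in $p'-p$. By Lemma \ref{linear}(i), $(\chi_{i}q)^{\sharp}$ vanishes on $\Pi$. Every term of $\gamma_{i,p}$ contains such a factor, so \eqref{gamma} gives
\begin{equation*}
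0=\gamma_{i,p}(\xi)=\sum_{l}c_{l}'\,|p_{l}-p|^{2}.
\end{equation*}
Hence $p_{l}=p$ for all $l$, and $\xi=\tau(p)$.
\end{proof}

\begin{thm}\label{cal}
There is an elliptic norm $\Psi$ on $W$ such that $\Psi(\xi)\ge|\omega(\xi)|$ for every simple $\xi$, and
\begin{equation*}
\Psi(\partial_{x_{1}}F\wedge\dots\wedge\partial_{x_{m}}F)=\omega(\partial_{x_{1}}F\wedge\dots\wedge\partial_{x_{m}}F)\qquad\mbox{on }X.
\end{equation*}
\end{thm}

\begin{proof}
The sets $\tau(\N)$ and $-\tau(\N)$ lie in the hyperplanes $\{\omega=1\}$ and $\{\omega=-1\}$. By Lemma \ref{beta}, their union $\Gamma$ is a compact submanifold. Choose $\varepsilon>0$ with $\varepsilon\beta_{p}(\tau(p'))\le1$ for all $p,p'$, and define
\begin{equation*}
\ell_{\pm\tau(p)}=\pm(\omega-\varepsilon\beta_{p}).
\end{equation*}
Then $(\Ha1)$ holds. By \eqref{betaest} and the Lipschitz continuity of $\tau$,
\begin{equation*}
\ell_{\tau(p)}(\tau(p))=1,\qquad 0\le\ell_{\tau(p)}(\tau(p'))\le1-c|\tau(p)-\tau(p')|^{2}.
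\end{equation*}
In particular $\ell_{\tau(p)}(-\tau(p'))\le0$. As $\Gamma$ is bounded, $(\Ha2)$ follows.

\noindent
Since $\conv\Gamma\cap\{\omega=1\}=\conv\tau(\N)$, Lemma \ref{hull} gives $(\Ha3)$. At the points of $\tau(\N)$, condition $(\Ha4)$ follows from the second inequality in \eqref{betaest}. If $\eta\in-\tau(\N)$ and $\xi\in Z$, then $|\xi-\eta|\ge2/|\omega|$, and so $\ell_{\eta}(\xi)\ge1-C|\xi-\eta|\ge1-L|\xi-\eta|^{2}$ for a suitable $L$.

\noindent
Theorem \ref{ext} now gives an elliptic norm with $\Psi\ge1$ on $Z$ and $\Psi=1$ on $\tau(\N)$. Both assertions follow because $\Psi$ is even and positively homogeneous.
\end{proof}

\section{\bf Mass growth estimate}
\noindent
We can now prove the main result. We write $F_{\theta}=F(\theta,\cdot)$, and denote by $E=\{x:(1,x)\in\Sigma\}$ the Cantor set removed from the fibre over $\theta=1$.

\begin{thm}\label{main}
Let $m\ge2$, $n\ge n_{0}(m)$ and $0<\alpha<m$. There exist an elliptic norm $\Psi$ on $\Lambda_{m}\R^{n}$ and a minimizer $T$ of $\F$ with the following properties.
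\begin{itemize}
\item[(i)] $T$ is given by integration, with multiplicity one, over a smooth oriented submanifold with boundary $M$, properly embedded in $\R^{n}\setminus\{0\}$. Moreover $\partial T=\cur{\partial M}$, and $\partial M$ is a smooth $(m-1)$-sphere which does not contain $0$.
\item[(ii)] $c\,r^{\alpha}\le\|T\|(\B_{r})\le C\,r^{\alpha}$ for $0<r\le1$. In particular
\begin{equation*}
\lim_{r\to0}r^{-m}\|T\|(\B_{r})=+\infty .
\end{equation*}
\end{itemize}
\end{thm}

\begin{proof}
Take $\rho=2^{-1/(m-\alpha)}$. Then $2\rho^{m}=\rho^{\alpha}<1$, so \eqref{rho} holds. Let $F$, $\omega$ and $\Psi$ be as in Section \ref{calib}, and put
\begin{equation*}
M=F_{1}(\overline{\B}_{1}\setminus E).
\end{equation*}
The map $F_{1}$ is an immersion. By Lemma \ref{inj} it is injective, and proper as a map from $\overline{\B}_{1}\setminus E$ to $\R^{n}\setminus\{0\}$. So $M$ is a bounded, properly embedded submanifold of $\R^{n}\setminus\{0\}$ with boundary $F_{1}(\partial\B_{1})$. We orient it through $F_{1}$.

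\noindent
The fibre of $h^{j}(P)$ over $1$ is the disjoint union of the $2^{j}$ sets $h^{j}(\{\theta\}\times P_{\theta})$ with $\theta^{2^{j}}=1$. Hence $M$ is the union of the sets
\begin{equation*}
M_{j}=\bigcup_{\theta^{2^{j}}=1}\rho^{j}F_{\theta}(P_{\theta}),\qquad j\ge0,
\end{equation*}
and the pieces overlap only along their boundaries. The area of $F_{\theta}(P_{\theta})$ is a positive continuous function of $\theta\in\Sone$, and $2^{j}\rho^{mj}=\rho^{\alpha j}$. Therefore
\begin{equation*}
c\rho^{\alpha j}\le\Ha^{m}(M_{j})\le C\rho^{\alpha j},\qquad M_{j}\subset\{c\rho^{j}\le|y|\le C\rho^{j}\}.
\end{equation*}
Summing geometric series, we find that $T=\cur{M}$ has finite mass and satisfies (ii).

\noindent
Next we check that there is no boundary at the origin. The currents $T_{j}=\sum_{l<j}\cur{M_{l}}$ converge to $T$ in mass, and
\begin{equation*}
\partial T_{j}=\cur{\partial M}-\sum_{\theta^{2^{j}}=1}(\rho^{j}F_{\theta})_{\#}\cur{\partial\B_{1}} .
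\end{equation*}
Each of the $2^{j}$ cycles in the sum bounds a cone with vertex $0$ and mass at most $C\rho^{mj}$. The total mass of these cones is at most $C\rho^{\alpha j}$, so the sum tends weakly to zero. Thus $\partial T=\cur{\partial M}$, and $T$ is an integral current satisfying (i).

\noindent
Finally, let $T'$ be an integral current with $\partial T'=\partial T$. Its orientation is simple $\|T'\|$-almost everywhere, and the constant form $\omega$ is exact. By Theorem \ref{cal},
\begin{equation*}
\F(T')\ge T'(\omega)=T(\omega)=\F(T).\qedhere
\end{equation*}
\end{proof}

\begin{remark}
For this minimizer, no finite nondecreasing function of $r$ bounds $r^{-m}\|T\|(\B_{r})$ from above near $r=0$. The masses in $\B_{1}$ of the blow-ups of $T$ at the origin tend to infinity along every sequence of scales.
\end{remark}

\noindent
We turn to the Plateau problem for discs. For a Jordan curve $J\subset\R^{n}$, let $\mathcal{C}(J)$ be the class of maps $u\in W^{1,2}(\B_{1},\R^{n})$, $\B_{1}\subset\R^{2}$, whose trace is a continuous weakly monotone parametrization of $J$. A map is called conformal if $|\partial_{1}u|=|\partial_{2}u|$ and $\partial_{1}u\cdot\partial_{2}u=0$ almost everywhere.

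\begin{cor}\label{cartan}
Let $n>n_{0}(2)$ and $\sigma\in(0,1)$. There exist an elliptic norm $\Psi$ on $\Lambda_{2}\R^{n}$, a smooth Jordan curve $J$, and a conformal minimizer $u$ of $\int_{\B_{1}}\Psi(\partial_{1}u\wedge\partial_{2}u)\,dx$ in $\mathcal{C}(J)$ such that $u\notin C^{0,\sigma}_{loc}(\B_{1})$. In particular $u\notin W^{2,2}_{loc}(\B_{1})$.
\end{cor}

\begin{proof}
Take $m=2$ and $\rho=1/4$. Let $A=\{4/5<|x|<9/10\}$, and let $f$ be a homogeneous function equal to $|x|$ on $\Sone\times A\Subset\inte P$. As components of $F$ we take the listed functions, then $Kf$ with $K$ to be chosen, and then zeros. Let $\Psi$ be given by Theorem \ref{cal}, and put $J=F_{1}(\partial\B_{1})$.

\noindent
Since $\rho=1/4$, the matrix $D_{x}F$ is invariant under $h$. It has rank two, so its singular values lie between two positive constants. Extended by $0$ on the null set $E$, the map $F_{1}$ is continuous, and hence Lipschitz, on $\overline{\B}_{1}$. The metric $g$ that it induces has bounded eccentricity. By the measurable Riemann mapping theorem \cite{Ahl}, there is an orientation preserving quasiconformal homeomorphism $w$ of $\overline{\B}_{1}$ which is conformal from $g$ to the Euclidean metric. Quasiconformal maps preserve null sets. So $u=F_{1}\circ w^{-1}$ is conformal, belongs to $\mathcal{C}(J)$, and satisfies $\Psi(\partial_{1}u\wedge\partial_{2}u)=\omega(\partial_{1}u\wedge\partial_{2}u)$ almost everywhere.

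\noindent
By Stokes' theorem, $|\int_{\B_{1}}v^{*}\omega|$ has the same value for all $v\in\mathcal{C}(J)$. As $\Psi\ge|\omega|$ on simple vectors, $u$ is a minimizer.

\noindent
We normalize the modulus of a ring as $2\pi$ divided by its capacity, so that $\{1<|x|<R\}$ has modulus $\log R$. In polar coordinates $(r,\vartheta)$ on $A$ we have $g=g^{0}+K^{2}dr^{2}$, with $g^{0}$ independent of $K$. Thus $\det g\ge K^{2}g^{0}_{\vartheta\vartheta}$. Testing with $10r-8$, the capacity of $(A,g)$ is at most
\begin{equation*}
100\int_{4/5}^{9/10}\int_{0}^{2\pi}\frac{g^{0}_{\vartheta\vartheta}}{\sqrt{\det g}}\,d\vartheta\,dr\le\frac{C}{K}.
\end{equation*}
We fix $K$ so large that the modulus $\mathfrak{m}$ of $(A,g)$ satisfies $\sigma\mathfrak{m}>\log4$.

\noindent
Let $h_{1}(x)=e_{1}/2+x/4$, so that $F_{1}\circ h_{1}=F_{1}/4$. The rings $A,h_{1}(A),\dots,h_{1}^{j-1}(A)$ are disjoint, have modulus $\mathfrak{m}$ with respect to $g$, and separate $h_{1}^{j}(\overline{\B}_{1})$ from $\partial\B_{1}$. Put $D_{j}=w(h_{1}^{j}(\overline{\B}_{1}))$. By superadditivity, the ring $\B_{1}\setminus D_{j}$ has modulus at least $j\mathfrak{m}$. Gr\"otzsch's estimate (see \cite[Chapter III]{Ahl}) then gives $\diam D_{j}\le Ce^{-j\mathfrak{m}}$. On the other hand $\diam u(D_{j})=4^{-j}\diam F_{1}(\overline{\B}_{1})$. So $\diam u(D_{j})/(\diam D_{j})^{\sigma}\to\infty$, and $u$ is not $\sigma$-H\"older continuous on the compact set $D_{1}\subset\B_{1}$. The last assertion follows from the Sobolev embedding.
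\end{proof}

\section{\bf Stationary submanifolds with linear growth}
\noindent
In this last section we apply Theorem \ref{ext} to a periodic map. Let $\T^{m}=\R^{m}/2\pi\Z^{m}$, and define $z:\R^{m}\to\R^{m}$ by
\begin{equation*}
z_{1}=m\,x_{1}-\sin x_{1}\sum_{a=2}^{m}\cos x_{a},\qquad z_{a}=\cos x_{1}\sin x_{a}\quad(2\le a\le m).
\end{equation*}
The matrix $Dz$ is periodic and even, and
\begin{equation}\label{z}
Dz(0)=\mathrm{Id},\qquad\dive z\equiv m .
\end{equation}

\begin{lem}\label{phi}
There are finitely many maps $g^{l}:\T^{m}\to\R^{m}$, whose components are trigonometric polynomials, such that $Dg^{l}_{1}(0)=Dg^{l}_{2}(0)=0$ and the function
\begin{equation*}
\varphi=\det Dz+\sum_{l}\det Dg^{l}
\end{equation*}
satisfies $\varphi(0)=1$, $D^{2}\varphi(0)<0$ and $|\varphi|<1$ on $\T^{m}\setminus\{0\}$.
\end{lem}

\begin{proof}
We first find smooth maps $g^{l}$. The function $\det Dz$ is even and equals $1$ at $0$. It has zero mean on $\T^{m}$, because $dz_{1}\wedge\dots\wedge dz_{m}$ is, up to sign, the differential of the periodic form $z_{2}\bigwedge_{a\ne2}dz_{a}$.

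\noindent
Cutting off the polynomials in Lemma \ref{jac}(ii), and reordering the factors with a change of sign if necessary, we obtain a sum $\psi$ of determinants of the required kind with $\psi=|x|^{2}$ near $0$. It also has zero mean. For large $K$, the function $\varphi_{0}=\det Dz-K\psi$ has a nondegenerate local maximum at $0$, with value $1$. Multiply $\varphi_{0}$ by a cut-off function supported near $0$, and subtract a small bump supported elsewhere. This gives a function $\varphi$ of zero mean with $\varphi=\varphi_{0}$ near $0$ and $|\varphi|<1$ away from $0$.

\noindent
The form $(\varphi-\varphi_{0})\,dx$ has zero integral, so it equals $d\lambda$ on $\T^{m}$. It vanishes near $0$, and as in (b) of Section \ref{calib} we may assume that $\lambda$ does too. By Lemma \ref{jac}(i) and a partition of unity, $d\lambda$ is a finite sum of Jacobians whose factors vanish near $0$. This proves the statement with smooth $g^{l}$.

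\noindent
Now approximate the $g^{l}$ in $C^{3}$ by trigonometric polynomials. Subtracting small linear combinations of the functions $\sin x_{a}$, we retain $Dg^{l}_{1}(0)=Dg^{l}_{2}(0)=0$. Then $\det Dg^{l}=O(|x|^{2})$, so the new function $\varphi$ still has value $1$ and zero gradient at $0$. It is $C^{2}$-close to the old one, and the remaining conditions persist.
\end{proof}

\begin{thm}\label{tube}
For every $m\ge2$ there exist $n$, an elliptic norm $\Psi$ on $\Lambda_{m}\R^{n}$, and a smooth, properly embedded, stationary submanifold $M\subset\R^{n}$, diffeomorphic to $\R\times\T^{m-1}$, which lies at bounded distance from a line and satisfies
\begin{equation}\label{lin}
\Ha^{m}(M\cap\B_{R}(y))\le CR\qquad\mbox{for all }y\in\R^{n},\ R\ge1 .
\end{equation}
\end{thm}

\begin{proof}
Choose a finite set $\mathcal{K}\subset\Z^{m}\setminus\{0\}$ which contains $e_{1},\dots,e_{m}$, contains no two opposite vectors, and includes up to sign all nonzero frequencies occurring in $z$ and in the $g^{l}$. Define
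\begin{equation*}
F(x)=\bigl(x_{1},(\cos k\cdot x,\ \sin k\cdot x)_{k\in\mathcal{K}}\bigr)\in\R^{n},\qquad n=1+2\,\#\mathcal{K}.
\end{equation*}
This is a proper embedding of $\R\times\T^{m-1}$. Its image $M$ lies at bounded distance from the first coordinate axis and is invariant under translation by $2\pi$ along that axis. This gives \eqref{lin}.

\noindent
The components of $F$ and the constant $1$ are linearly independent, and they span a translation invariant space of functions. For $f$ in this space and $y\in\R^{m}$, let $f[y]$ be the unique covector such that $x\mapsto f[y](F(x))-f(x-y)$ is constant. It depends smoothly and periodically on $y$. Moreover $\partial_{y_{a}}(f[y])=-(\partial_{a}f)[y]$, and $f[y]=0$ when $f$ is constant. For $x,y\in\T^{m}$ put
\begin{equation*}
\tau(x)=\partial_{1}F(x)\wedge\dots\wedge\partial_{m}F(x),\qquad
\omega_{y}=z_{1}[y]\wedge\dots\wedge z_{m}[y]+\sum_{l}g^{l}_{1}[y]\wedge\dots\wedge g^{l}_{m}[y].
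\end{equation*}
Then
\begin{equation}\label{kernel}
\omega_{y}(\tau(x))=\varphi(x-y).
\end{equation}
By Lemma \ref{phi}, $\tau$ is injective and $\tau(\T^{m})$ is disjoint from $-\tau(\T^{m})$. Differentiating \eqref{kernel} in $x$ and in $y$, and using that $D^{2}\varphi(0)$ is invertible, we see that $\tau$ is an immersion. So $\Gamma=\tau(\T^{m})\cup-\tau(\T^{m})$ and $\ell_{\pm\tau(y)}=\pm\omega_{y}$ satisfy $(\Ha1)$. They satisfy $(\Ha2)$ because
\begin{equation*}
-1+c\le\varphi(x-y)\le1-c\dist(x,y)^{2}.
\end{equation*}
Theorem \ref{ext}, with $Z=\emptyset$, gives an elliptic norm with $D\Psi(\tau(y))=\omega_{y}$.

\noindent
Let $Y\in C_{c}^{\infty}(\R\times\T^{m-1},\R^{n})$. The first variation of $\F$ at $F$ in the direction $Y$ is
\begin{equation*}
\int\sum_{a=1}^{m}\omega_{y}\bigl(\partial_{1}F\wedge\dots\wedge\partial_{a-1}F\wedge\partial_{a}Y\wedge\partial_{a+1}F\wedge\dots\wedge\partial_{m}F\bigr)\,dy,
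\end{equation*}
with all derivatives evaluated at $y$. The covectors $g^{l}_{1}[y]$ and $g^{l}_{2}[y]$ annihilate every $\partial_{b}F(y)$. So the determinants coming from $g^{l}$ have two rows that vanish outside the $a$-th column, and they are zero. By \eqref{z}, $z_{a}[y](\partial_{b}F(y))=\delta_{ab}$. The first variation therefore equals
\begin{equation*}
\int\sum_{a=1}^{m}z_{a}[y](\partial_{a}Y)\,dy=\int(\dive z)[y](Y)\,dy=0,
\end{equation*}
since $\dive z$ is constant.
\end{proof}

\begin{remark}
As $\varepsilon\to0$, the varifolds of $\varepsilon M$ with weight $\varepsilon^{1-m}$ subconverge to a nonzero stationary $m$-varifold whose mass is a multiple of the length measure on a line. By the rectifiability theorem of \cite{DDG}, the norm of Theorem \ref{tube} does not satisfy the atomic condition.
\end{remark}

\noindent
On a stationary submanifold the anisotropic mean curvature vanishes, and the Michael--Simon inequality reduces to \eqref{sob} below.

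\begin{cor}\label{ms}
Let $\Psi$ and $M$ be as in Theorem \ref{tube}.
\begin{itemize}
\item[(i)] There is no constant $C$ such that
\begin{equation}\label{sob}
\Bigl(\int_{M}|v|^{\frac{m}{m-1}}\,d\Ha^{m}\Bigr)^{\frac{m-1}{m}}\le C\int_{M}|\nabla^{M}v|\,d\Ha^{m}\qquad\mbox{for all }v\in C_{c}^{\infty}(M).
\end{equation}
\item[(ii)] There are smooth, properly embedded, stationary submanifolds through the origin with arbitrarily small area in $\B_{1}$.
\item[(iii)] There is a stationary integral $m$-varifold whose support is all of $\R^{n}$.
\end{itemize}
\end{cor}

\begin{proof}
(i) Let $v$ be a function of $x_{1}$ with $|v'|\le2$, equal to $1$ on $[-R,R]$ and to $0$ outside $[-R-1,R+1]$. As $R\to\infty$ the left-hand side of \eqref{sob} diverges, while the integral on the right stays bounded.

\noindent
(ii) Translate $M$ so that it contains the origin. All translates and dilates of $M$ are stationary. By \eqref{lin}, for $0<\varepsilon\le1\le R$ and every $y\in\R^{n}$,
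\begin{equation}\label{thin}
\Ha^{m}\bigl((y+\varepsilon M)\cap\B_{R}\bigr)\le CR\,\varepsilon^{m-1}.
\end{equation}
Take $y=0$ and $R=1$, and let $\varepsilon\to0$.

\noindent
(iii) Let $(y_{j})$ be dense in $\R^{n}$. By \eqref{thin}, the sum of the varifolds of the submanifolds $y_{j}+2^{-j}M$ converges locally in mass. It is a stationary integral varifold, and its support contains every $y_{j}$.
\end{proof}

\end{document}
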